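\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathcal A}}
\def\N{{\mathcal N}}
\def\O{{\mathcal O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Gr\"unbaum's conjecture on simplicial line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arrangement of lines in the real projective plane is simplicial if all its faces are triangles. We show that a simplicial arrangement with sufficiently many lines is a near-pencil or comes from a regular polygon. Thus only finitely many simplicial arrangements are sporadic, as conjectured by Gr\"unbaum. This was previously known under a linear bound on the number of double points. We give two applications: every large simplicial arrangement is supersolvable, and, apart from near-pencils, only finitely many are realizable over number fields of bounded degree.
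\end{abstract}

\section{Introduction}

Melchior \cite{Me} showed that an arrangement of lines in $\R P^2$, not all concurrent, with $t_k$ vertices of multiplicity $k$, satisfies
\begin{equation}\label{eq:mel}
t_2\ge 3+\sum_{k\ge4}(k-3)t_k,
\end{equation}
with equality exactly when every face is a triangle. Such arrangements are called \emph{simplicial}. Three infinite families are known. The family $\mathcal R(0)$ consists of the near-pencils, in which all lines but one are concurrent. The family $\mathcal R(1)$ consists of the $m$ sides and $m$ axes of a regular $m$-gon. For even $m$ one may add the line at infinity, which gives $\mathcal R(2)$. All other combinatorial types are called \emph{sporadic}.

Gr\"unbaum \cite{Gr72,Gr09} catalogued about ninety sporadic arrangements and conjectured that there are only finitely many. Cuntz \cite{Cu12,Cu22} added to the catalogue. Recently Silva \cite{Si} found an example with $51$ lines, which refutes the expected bound of $37$ lines but leaves finiteness open. The crystallographic and the supersolvable cases were classified by Cuntz and Heckenberger \cite{CH} and by Cuntz and M\"ucksch \cite{CM}; see also \cite{Cu26} for arrangements with a special vertex. The closest earlier result is the following, which rests on the structure theorem of Green and Tao \cite{GT}.

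\begin{theorem}[Panov and Tahar \cite{PT}]\label{thm:PT}
For each $K$ there are only finitely many sporadic simplicial arrangements with $t_2\le Kn$, where $n$ is the number of lines.
\end{theorem}

In this paper we remove the hypothesis on $t_2$.

\begin{theorem}\label{thm:main}
There is an $n_0$ such that every simplicial arrangement of at least $n_0$ lines in $\R P^2$ is combinatorially equivalent to a member of $\mathcal R(0)$, $\mathcal R(1)$ or $\mathcal R(2)$.
\end{theorem}

The proof uses compactness and gives no value for $n_0$.

\paragraph{Discussion.}
The proof follows the principle of Elekes and Szab\'o \cite{ES12,ES13} that an excess of algebraic coincidences comes from a group. We view the arrangement from a typical pair of lines. If the nearby lines run in three directions, they form a triangular grid, and so lie on a cubic as in \cite{GT}. If they run in at least four directions, we show that they are projectively rigid. If the directions have a continuous part, an argument with valuations then places the lines in generalized arithmetic progressions, and this contradicts the zone theorem. What remains are grids on cubics and patterns of parallel lines. We show that both extend to a positive proportion of the arrangement.

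Several ingredients have precedents. Projective rigidity of configurations with many collinear triples was studied by Dvir, Garg, Oliveira and Solymosi \cite{DGOS}. The recent preprint \cite{CT} obtains a cubic from quadratically many collinear triples when collinearity is bounded. We do not use it, since vertices of high multiplicity are a main difficulty here. Valuations and the product formula were applied to incidence problems in \cite{OAI,So}. Mass transport is used as in \cite{AL}, and the count in Lemma~\ref{lem:typ} is the usual proximity argument behind the Szemer\'edi--Trotter bound.

\paragraph{Applications.}
The first part of the next statement is the conjecture of \cite{CM}, with $37$ replaced by an unspecified constant.

\begin{corollary}
(a) Every simplicial arrangement with at least $n_0$ lines is supersolvable.\\
(b) For each $d$, only finitely many simplicial arrangements other than near-pencils can be realized over real number fields of degree at most $d$.
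\end{corollary}
\begin{proof}
The three families are supersolvable \cite{CM}. The members of $\mathcal R(1)$ and $\mathcal R(2)$ are projectively unique (see \cite{PT}). Four consecutive axes of the $m$-gon have cross-ratio $4\cos^2(\pi/m)$, whose degree tends to infinity with $m$.
\end{proof}

Section~\ref{sec:main} derives Theorem~\ref{thm:main} from three propositions. These are proved in Sections~\ref{sec:local}, \ref{sec:flat} and~\ref{sec:curved}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Setup}

Suppose that the theorem fails. We pass to an ultrapower ${}^*\R$ and fix a hyperfinite sporadic arrangement $\A$ with an infinite number $n$ of lines. We use countable saturation, overspill, underspill, Loeb measure and Keisler's Fubini theorem; see \cite{LW}. The notation $O(R)$ means a finite multiple of $R$, and $o(R)$ an infinitesimal multiple. An \emph{algebraic number} is always a standard one. We identify lines with points of the dual plane, so a pencil is a dual line, and a line may lie on a cubic.

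The \emph{star} of a vertex is the union of the faces containing it. We need three elementary facts.
\begin{itemize}
\item[(S1)] No two adjacent vertices are both double.
\item[(S2)] The star of a vertex of multiplicity $m$ is a convex polygon with at least $m$ sides.
\item[(S3)] Every double point has a neighbor of multiplicity at least four.
\end{itemize}
The first two are in \cite[Section 2]{PT}. If (S3) fails at a point, its star is a quadrilateral with triple corners. Each pair of opposite sides then bounds a digon made of the star and two more faces. Any seventh line must pass through the apexes of both digons, so $n\le7$.

\paragraph{The tiling.}
Choose a generic affine chart and sort the lines by slope. Give the $i$th line $\ell$ the \emph{label} $i/n$ and the vector $e(\ell)=(\cos\frac{\pi i}n,\sin\frac{\pi i}n)$. For a face $f$, let $u(f)$ be the sum of $e(\ell)$ over the lines below $f$. The points $u(f)$ are the vertices of a tiling of a regular $2n$-gon with unit sides, dual to $\A$ (de Bruijn \cite{dB}; see also \cite[Section 2.2]{OM}).

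A vertex of multiplicity $m$ corresponds to a tile of diameter at most $m$. We cut this tile into rhombi, one for each pair of lines through the vertex. Such a pair, or its rhombus, is called a \emph{crossing}. The rhombi involving a given line form a \emph{ribbon}, which joins two opposite sides of the polygon. Moving across one line of $\A$ changes $u$ by a unit vector.

All balls $B(x,R)$ are taken in the tiling. A face, vertex, crossing or line is said to be in, or to meet, a ball if its point, tile, rhombus or ribbon does. The \emph{vicinity} of a crossing $x$ is the part of $\A$ at finite distance from $x$.

\paragraph{Measures.}
At an infinite scale $R$ we use the Loeb measure of counting measure, divided by $R$ for lines and by $R^2$ for crossings. We call the former \emph{mass}. When no ball is specified, $R=n$. Almost every crossing has two labels that are not infinitely close modulo $1$, so its rhombus has non-infinitesimal area. Hence area and counting measure have the same null sets. We use two standard tools, both for all of $\A$ and inside balls.
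\begin{itemize}
\item[(T1)] \emph{The maximal inequality.} For an internal set $E$ of crossings, the points $y$ such that some $B(y,r)$ with $r\ge1$ contains more than $\lambda r^2$ members of $E$ have area $O(|E|/\lambda)$. So, around almost every point, a given null set is null at all scales, and a decreasing sequence of sets with measures tending to $0$ has densities tending to $0$ uniformly in the scale. The same holds along lines. It also holds for sets of lines, because a line meeting $B(y,r)$ has at least $r/2$ crossings in $B(y,2r)$.
\item[(T2)] \emph{Mass transport.} Among infinite, locally finite vicinities, almost every one avoids a given null set, and contains either no members or infinitely many members of a given measurable set. Along almost every line, membership recurs in both directions.
\end{itemize}

\subsection{Typical crossings}

A crossing is \emph{proper} if its vertex has multiplicity $o(n)$. A \emph{convex arc} is an arc of the boundary of a face of a subarrangement. It is in a ball if all its vertices are.

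\begin{lemma}\label{lem:typ}
For almost every proper crossing $x$ there is a standard $C$ such that the following hold for all $1\le R=o(n)$.\\
(a) The ball $B(x,R)$ contains at most $CR^2$ crossings and meets at most $CR$ lines.\\
(b) If $R$ is infinite, then every vertex in $B(x,R)$ has multiplicity $o(R)$, and every convex arc in $B(x,R)$ has $o(R)$ sides.
\end{lemma}
\begin{proof}
Part (a) follows from (T1). For (b), fix a standard $c>0$.

By the Szemer\'edi--Trotter theorem \cite{ST}, there are $O(n^2/m^3+n/m)$ vertices of multiplicity between $m$ and $2m$. The points within $2m/c$ of their tiles have area $O(n^2/m+nm)$. The sum over dyadic $m\in[k,n/k]$ is $O(n^2/k)$. There are countably many vertices whose multiplicity is not $o(n)$, and almost no point outside their tiles is within $o(n)$ of them. This proves the first claim.

For the second, take $b$ centers at mutual distances at least $10R$. Suppose that within $R$ of each there is a convex arc with at least $cR$ sides, whose vertices have multiplicity at most $R$. These arcs are disjoint. Two disjoint convex arcs have $O(1)$ common supporting lines, since two disjoint graphs of convex or concave functions have at most two.

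Along each ribbon, list the arcs that have a side on it. If $cRb\ge2n$, there are at least $cRb/2$ consecutive pairs in these lists. The ribbons have total length $O(n^2)$, so half of these pairs are at distance at most $D=O(n^2/(Rb))$. Only $O(b(1+D/R)^2)$ pairs of centers are that close. Hence $R=O((1+D/R)^2)$, and so $b=O(n^2R^{-5/2}+n/R)$ for large $R$. The points near such arcs therefore have area $O(n^2R^{-1/2}+nR)$. Sum over dyadic $R\in[k,n/k]$ and let $k\to\infty$.
\end{proof}

A \emph{typical} crossing is a proper one outside a null set, which we enlarge countably many times. By (T1), we may assume that almost every crossing in any ball of radius $o(n)$ around a typical crossing is typical. In the next two lemmas $x$ is typical and $R=o(n)$ is infinite.

\begin{lemma}\label{lem:arc}
Let $K\ge1$ be standard. Let $\Omega$ be a face of a subarrangement that contains all faces in $B(x,R)$, but not all faces in $B(x,KR)$. Then $\partial\Omega$ has an arc in $B(x,3KR)$ through which at least $R/3$ lines enter the interior of $\Omega$.
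\end{lemma}
\begin{proof}
The faces inside $\Omega$ that touch $\partial\Omega$ form a path with unit steps, and each step crosses an entering line. This path meets $B(x,KR+o(R))$. It either reaches the boundary of the polygon or surrounds $B(x,R-o(R))$. So it makes at least $R-o(R)$ consecutive steps in $B(x,3KR)$. Each line accounts for at most two steps.
\end{proof}

\begin{lemma}\label{lem:zone}
There is an absolute constant $c_1>0$ with the following property. Let $L$ be any line, not necessarily in $\A$, that meets a face in $B(x,R+o(R))$. Then the lines meeting $B(x,3R)$ cut $L$ in at least $c_1R$ distinct points.
\end{lemma}
\begin{proof}
Let $k$ be the number of these points. At each of them, keep the (at most two) lines adjacent to $L$ in the pencil. Call the resulting arrangement $\mathcal E$, so $|\mathcal E|\le2k$.

Some segment of $L$ in $B(x,2R)$ is crossed by at least $R/2$ lines. Let $p$ be a vertex on this segment. The sides of its star lie on lines meeting $B(x,3R)$. They belong to $\mathcal E$, since only lines through $p$ enter the star. So the star is a union of faces of $\mathcal E$ that touch $L$. A face of $\mathcal E$ lies in at most three stars.

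By the zone theorem \cite{EOS}, applied to two small translates of $L$, the faces of $\mathcal E$ touching $L$ have $O(k)$ edges in total. By (S2), the multiplicities of the vertices $p$ add up to $O(k)$. Hence $R=O(k)$, with an absolute constant.
\end{proof}

\subsection{The local structure}

\begin{definition}
A typical crossing $x$ is \emph{flat} if there are a line $L(x)$, its \emph{horizon}, and an affine chart with $L(x)$ at infinity, such that:
\begin{itemize}
\item[(i)] the lines of the vicinity have algebraic coordinates;
\item[(ii)] each of them has parallel lines of the vicinity on both sides;
\item[(iii)] for each standard $\epsilon>0$, there are finitely many parallel classes that contain all but $\epsilon r$ of the lines meeting $B(x,r)$, for every standard $r\ge1$.
\end{itemize}
It is \emph{curved} if all vertices of the vicinity are triple and its lines lie on a cubic $\Gamma(x)$ that is not a union of three concurrent dual lines.
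\end{definition}

\begin{proposition}\label{prop:local}
Almost every proper crossing is flat or curved.
\end{proposition}

\begin{proposition}\label{prop:flat}
For almost every flat $x$ there is a standard $c>0$ such that the lines meeting $B(x,cn)$ lie in finitely many pencils.
\end{proposition}

\begin{proposition}\label{prop:curved}
For every reduced cubic $\Gamma$ that is not a union of three concurrent dual lines, there is a set $Z(\Gamma)$ of $O(1)$ lines, such that the following hold.\\
(a) For almost every curved $x$ there is a standard $c>0$ such that all lines meeting $B(x,cn)$ lie in $\Gamma(x)\cup Z(\Gamma(x))$.\\
(b) If $\Gamma$ contains almost every line, and a component of degree at least two has positive mass, then $\A\subset\Gamma\cup Z(\Gamma)$.
\end{proposition}

\subsection{The global structure}

Call an irreducible dual curve of degree at most three \emph{heavy} if the lines of $\A$ on it have positive mass. There are countably many heavy curves, and almost every line lies on at most one.

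Countably many of the balls in Propositions~\ref{prop:flat} and~\ref{prop:curved}(a) cover almost all proper crossings. So both lines of almost every proper crossing $x$ lie on heavy curves. These curves are pencils if $x$ is flat, and components of $\Gamma(x)$ if $x$ is curved. The two lines of an improper crossing lie in a heavy pencil. Hence almost every line lies on a heavy curve.

Not all heavy curves are pencils. Indeed, by (S2) the sides of the star at the vertex of a heavy pencil have positive mass, while a convex polygon has at most two sides in each pencil. So let $C$ be a heavy curve of degree two or three. Almost every crossing $x$ that involves a line of $C$ is proper, and hence is curved with $\Gamma(x)\supset C$. If $C$ is a cubic, it follows that almost every line lies on $C$.

Suppose that $C$ is a conic, and put $A=\A\cap C$. Then all other heavy curves are pencils. We claim that there is only one. A line $b\notin C$ defines an involution $\iota_b$ of $C$, which exchanges two lines of $C$ that meet on $b$. For almost every $b$ in a heavy pencil, almost every crossing of $b$ with $A$ is a triple point, so $\iota_b$ maps almost all of $A$ into $A$. The product $\iota_b\iota_{b'}$ determines the point $b\cap b'$ through its complex fixed points. So two heavy pencils would give at least $cn^2$ automorphisms of $C$ that map almost all of $A$ into $A$, for a standard $c>0$. Each of these sends at least $|A|/2$ triples of consecutive members of $A$ to triples of consecutive members, and is determined by one such pair of triples. So there are at most $4|A|$ of them, a contradiction.

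In both cases a cubic $\Gamma$ satisfies the hypotheses of Proposition~\ref{prop:curved}(b), so $\A\subset\Gamma\cup Z(\Gamma)$. Apart from at most one point, every vertex of multiplicity at least four lies on a line of $Z(\Gamma)$. Equality in \eqref{eq:mel} now gives $t_2=O(n)$, contradicting Theorem~\ref{thm:PT}. This proves Theorem~\ref{thm:main}, given the three propositions. \qed

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}

\subsection{Homogeneous scales}

Along a line, and for a rational $\theta$, let $c_\theta(t)$ count how many of the first $t$ crossings are with lines of label at most $\theta$. An infinite $R=o(n)$ is \emph{homogeneous} at $x$ if, for almost every line at distance $O(R)$ from $x$, each $c_\theta$ is affine up to $o(R)$ on every stretch of $O(R)$ crossings there. The \emph{limit plane} is obtained by centering the tiling at $x$, dividing by $R$ and taking standard parts.

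\begin{lemma}\label{lem:hom}
Let $x$ be typical.\\
(a) Every interval $[R_1,R_2]$ with $R_1$ and $R_2/R_1$ infinite and $R_2=o(n)$ contains a homogeneous scale.\\
(b) At a homogeneous scale, almost every ribbon becomes a straight line in the limit plane, whose direction is a function of the standard part of its label. The mass of the labelled lines is translation invariant, so it is given by a finite measure $\nu$ on directions. Almost every crossing involves two distinct directions, and $\operatorname{supp}\nu$ has at least three points.\\
(c) There is an infinite $N$ such that all infinite $R\le N$ are homogeneous at $x$, with the same distribution of labels and directions. We write $\nu_x$ for the measure $\nu$. Almost every $y\in B(x,N)$ has the same distribution as $x$.
\end{lemma}
\begin{proof}
(a) Fix standard $\eta,K,\theta$. Call a position on a line bad at the dyadic scale $R$ if $c_\theta$ is not within $\eta R$ of an affine function on the $KR$ crossings around it. Since $c_\theta$ is Lipschitz, Dorronsoro's estimate \cite{Do} bounds the number of bad (position, scale) pairs on each line by $O(n)$. So the number of dyadic $R$ for which $B(x,KR)$ contains $\eta R^2$ bad positions has finite mean over $x$, and is finite for typical $x$. Now use saturation.

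(b) By (T1) along lines, crossings between infinitely close labels have zero frequency. So almost every ribbon is straight and is traversed at a constant positive speed. Ribbons with distinct limits cross in the limit plane exactly when their limits do. Crossings of ribbons with the same limit are null, since almost all of them lie on countably many limit lines, which have area zero. In particular, at least two directions occur.

The orientation of a crossing is fixed by the order of the two labels, and equal labels almost never cross. So the direction is a monotone function of the label. Along almost every line, the crossings with labels in a given interval are uniformly spread. This gives translation invariance for the lines transversal to it, and we apply this to two lines of distinct directions. Finally, the three sides of almost every face have distinct directions.

(c) By Birkhoff's theorem and overspill there is an infinite $N_0$ such that, around almost every crossing, the label frequencies along its two lines are the same on all infinite stretches of length at most $N_0$. By (T1), all infinite $R=o(N_0)$ are homogeneous at $x$. The frequencies along the two lines through $x$ give the directions and speeds of these lines. They also give the rate at which lines with any given labels cross them, and so they determine the whole distribution. Take any infinite $N=o(N_0)$.
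\end{proof}

\begin{lemma}\label{lem:conn}
At a homogeneous scale, consider the lines that meet a given disk of the limit plane and have direction in a Borel set $D$. Assume that $\nu|_D$ has at least two points in its support. For every standard $\delta>0$ there is a standard $\epsilon>0$, depending only on $\nu|_D$ and the disk, such that the following holds. If a measurable equivalence relation on these lines holds for all their crossings in the disk outside a set of measure $\epsilon$, then one class contains all of them outside a set of mass $\delta$.
\end{lemma}
\begin{proof}
Suppose that almost no crossing joins a set $X$ of these lines to its complement. Let $\rho(w,z)$ be the conditional probability that a line with direction $w$ through $z$ lies in $X$. Then $\rho(w,z)(1-\rho(w',z))=0$ for almost all $z$ and $w\ne w'$. So $\rho$ is a $\{0,1\}$-valued function of $z$ alone. It is constant along two directions, and hence constant. Weak compactness gives the quantitative statement for two classes, and the general case follows by grouping classes.
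\end{proof}

\subsection{Four directions}

\begin{lemma}\label{lem:affine}
Let $R$ be homogeneous at $x$, and let $\operatorname{supp}\nu$ have at least four points. Let $W$ be the union of the faces at distance $O(R)$ from $x$. After a projective change of coordinates, every point of every face $f\subset W$ is infinitely close to $(u(f)-x)/R$.
\end{lemma}
\begin{proof}
Fix directions $w_1,\dots,w_4\in\operatorname{supp}\nu$. By saturation, every line of the limit plane with one of these directions is the limit of a ribbon. Choose one such line of $\A$ for each, and call it a \emph{guide}. Two guides cross in $W$ exactly when their directions differ. Let $t_i$ be the linear coordinate on the limit plane that is constant along $w_i$.

A generic straight line of the original plane crosses each guide at most once, so each $t_i$ is monotone along it. This has two consequences. First, $W$ is convex. Second, if such a line meets $W$, its path in the limit plane stays in two opposite sectors among the eight formed by the $\pm w_i$. So \emph{each side of it contains an open cone made of three sectors}.

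Select six guides of each direction. At most six of these $24$ lines are concurrent. By Barthe's theorem \cite{Ba}, after a linear change of coordinates their unit normals $\alpha\in{}^*\R^3$ satisfy $\sum\alpha\alpha^T=8I$. Now take standard parts on the unit sphere. Each guide becomes a great circle, and
\begin{equation}\label{eq:bal}
\text{at most $8$ of the selected circles coincide, and at most $16$ are concurrent.}
\end{equation}
The closure of the standard part of $W$ is a convex subset $K$ of a hemisphere. The circles of two guides with different directions share a point of $K$.

The set $K$ has an interior. Otherwise it lies on a great circle $\lambda$. The selected circles other than $\lambda$ come from at least three directions, so they all meet $\lambda$ in the same projective point. This contradicts \eqref{eq:bal}.

Next we show that $K$ is a hemisphere. If not, let $p$ be an extreme point of $K$, or a vertex if $K$ is a lune. Suppose that guides of three different directions have circles that miss $p$. Then some linear form is positive at $p$ and negative on the parts of these circles in $K$. The positive side of the corresponding line contains a cone of three sectors. One of the three guides enters that cone, which is a contradiction.

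So we may assume that all guides of directions $w_3$ and $w_4$ pass through $p$. By \eqref{eq:bal}, at least three selected guides of one other direction miss $p$. They bound two disjoint strips in $W$, and one of these has no point infinitely close to $\pm p$. A $w_3$-guide and a $w_4$-guide that cross in this strip have the same circle. Any two guides of these directions are linked by a chain of such crossings. So $12$ selected circles coincide, against \eqref{eq:bal}.

Regard the hemisphere as an affine plane. Each guide becomes an affine line or the line at infinity. The affine guides of direction $w_i$ are parallel, say with normal $n_i$. They occupy an interval $J_i$ of values of $t_i$, on which their position $X_i(t_i)$ is monotone. By \eqref{eq:bal}, we may assume that $n_1,n_2$ are independent and that $J_1,J_2$ have positive length.

For any such pair $i,j$, the points of $W$ over the open parallelogram $J_i\times J_j$ are finite. So all guides meeting it are affine, and each $X_k$ is a linear combination of $X_i$ and $X_j$ there, at points of continuity. We may assume that $n_3$ is independent of $n_1$. Then the open parallelograms $J_1\times J_2$ and $J_1\times J_3$ contain each other, which forces $J_2=J_3=J_4=\R$.

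If two of $n_2,n_3,n_4$ were parallel, the corresponding functions would agree up to sign on a strip. They would then be constant, and $12$ selected circles would coincide. So these normals are pairwise independent, and $X_4=aX_2+bX_3$ on the whole plane, with $ab\ne0$. Monotone solutions of this Pexider equation are affine. They are not constant, by \eqref{eq:bal}. The lemma follows.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem:rigid}
For almost every $x$ such that $\operatorname{supp}\nu_x$ has at least four points, there is a projective frame in which all lines of the vicinity of $x$ have algebraic coordinates.
\end{lemma}
\begin{proof}
Fix an infinite $R\le N$ and use the coordinates of Lemma~\ref{lem:affine}, so that $B(x,R)$ becomes the unit disk. Let $\xi$ be an internal first-order deformation of the lines meeting the disk that preserves the vertices in it. Thus $\xi(\ell)$ is an affine function on $\ell$, the normal velocity. Each vertex $v$ has a velocity $\zeta(v)$ with these normal components. We first show that $\xi$ agrees with a projective vector field on almost every line.

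\smallskip\noindent\emph{Step 1: a spreading property.}
Let $Y$ be either the set of lines where $\xi\neq0$ or the set where $\xi$ is infinite. We claim that $Y$ is null if its mass is at most some standard $c_0>0$, depending only on $\nu_x$.

Suppose that a line has two vertices at distinct limit positions, each lying on two lines outside $Y$ with distinct directions. Then the line is itself outside $Y$. So, along almost every line of $Y$, almost every vertex has at most one line outside $Y$. By (S1), at least a third of the lines crossing any segment of it belong to $Y$.

For small $c_0$, this shows that almost no line of $Y$ meets the disk of radius $1/2$. If $Y$ is not null, take a line of $Y$ whose distance from the center is nearly the essential minimum. Near its closest point, almost all lines of $Y$ that cross it do so at a small angle. Such lines form a small share of its crossings, a contradiction.

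\smallskip\noindent\emph{Step 2: the velocity is locally constant.}
Let $\tau$ be the least number such that, for some projective field $P$, we have $|\xi-P|\le\tau$ on all but $c_0R$ lines. Subtract $P$. If $\tau=0$, we are done by Step~1. Otherwise scale so that $\tau=1$. Then $\xi$ is finite almost everywhere.

In almost every vicinity, all angles of faces are non-infinitesimal and change at finite rates. By the law of sines, the logarithmic derivatives of the lengths of its edges differ by finite amounts. Hence
\[\zeta(v')-\zeta(v)=s(v'-v)+O(h)\]
throughout the vicinity. Here $s$ is a scalar and $h$ is the diameter of one face, which is infinitesimal.

If $sh$ is not infinitesimal, the standard part of $\zeta$ embeds the vicinity in $\R^2$. Then, for standard $k$, only finitely many faces have an image of area at least $1/k$ inside the disk of radius $k$, and for some $k$ there is such a face. By (T2) this almost never happens. So the standard part of $\zeta$, which we again call $\zeta$, is constant on almost every vicinity.

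\smallskip\noindent\emph{Step 3: the velocity is projective.}
By Lemma~\ref{lem:hom}(c), crossings with given labels have the same density in almost every vicinity. So the law of $\zeta$ at a crossing $(a,b)$, conditioned on the limits of $a$ and $b$, depends only on their intersection point $z$. Under this conditioning, the components of $\zeta$ normal to $a$ and to $b$ are independent, since crossings carry the product measure.

For almost every $z$ we thus get three pairwise independent components that satisfy a linear relation with nonzero coefficients. After rescaling them, their characteristic functions satisfy $|\varphi_3|=|\varphi_1\varphi_2|$ and $|\varphi_1|=|\varphi_2\varphi_3|$. So $|\varphi_2|=1$ near $0$, and by symmetry all three components are constant. Hence $\zeta$ is a measurable function of $z$.

For four distinct directions $w_i$, the normal component $\zeta_i$ is affine along almost every line of direction $w_i$. Since $\zeta_1$ is a combination of $\zeta_2$ and $\zeta_3$, it is also annihilated by second differences along $w_2$ followed by second differences along $w_3$. By Fr\'echet's theorem on measurable solutions of difference equations, $\zeta$ is a polynomial. The binary cubic $\det(w,D^2\zeta(w,w))$ vanishes in four directions, and so vanishes identically. Thus $\zeta$ preserves lines and is projective. Subtracting it makes $\xi$ infinitesimal almost everywhere, which contradicts the choice of $\tau$.

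\smallskip\noindent\emph{Step 4: algebraicity.}
Let $j_y$ be a coordinate of a line in the vicinity of $y$, in the frame given by four others. Let $V(y,r)$ be the variety defined by the concurrences in $B(y,r)$. For almost every $y\in B(x,R)$, the differential $dj_y$ vanishes on the Zariski tangent space of $V(y,3R)$ at $\A$. Otherwise a generic $\xi$ would change $j_y$ for a set of $y$ of positive measure, whereas $\xi$ is projective on almost every vicinity.

This holds for all small infinite $R$. By underspill, for almost every $y$ it holds for some $V(y,r)$ with $r$ standard. That is a standard variety over $\mathbb Q$. The points where $dj_y$ vanishes on its tangent space form a constructible set over $\mathbb Q$, on whose components $j_y$ is constant. So $j_y$ is algebraic.
\end{proof}

\subsection{An additive obstruction}

Suppose that each line $a$ is represented, internally, by a linear form $\hat a\in{}^*\R^3$. Call a vertex \emph{tame} if the forms of any three lines through it satisfy a linear relation with algebraic coefficients.

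\begin{lemma}\label{lem:add}
Let $R$ be homogeneous at $x$, and suppose that $\nu$ is not purely atomic. Then there is a standard $\epsilon>0$ such that, for every choice of forms, the crossings in $B(x,3R)$ at or adjacent to a vertex that is not tame have measure greater than $\epsilon$.
\end{lemma}
\begin{proof}
Suppose that they have measure at most $\epsilon$. Consider a family of concurrent triples, of positive measure, with $\hat c=\alpha\hat a+\beta\hat b$ for fixed $\alpha,\beta$. By the theorems of Balog--Szemer\'edi--Gowers and Freiman \cite{TV}, a positive mass of the forms $\hat a$ lies in a generalized arithmetic progression of standard rank and size $O(R)$. By exhaustion, countably many such progressions cover the lines of almost every triple at a tame vertex. Assign one progression to each covered line.

Call two progressions \emph{commensurable} if a nonzero algebraic multiple of one meets a translate of the other in a positive proportion of its elements. By Ruzsa's covering lemma this is an equivalence relation, and each progression is then covered by finitely many translates of a multiple of the other. Fixing $c$ in a family as above shows that the lines of almost every tame triple have commensurable progressions.

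By (S1), a face has at most one double vertex. So the two lines of a double point are linked by two triples at adjacent vertices. Lemma~\ref{lem:conn} now applies. If $\epsilon$ is small in terms of a standard $\delta>0$, then the forms of all lines meeting $B(x,3R)$, apart from mass $\delta$, lie in finitely many sets $\lambda_iG+t_i$ for a single progression $G$. Choose $\delta$ less than $c_1/2$, and less than the mass of the lines with non-atomic directions that meet $B(x,R)$.

Let $k$ be a large standard integer. Cut each set $\lambda_iG+t_i$ into finitely many boxes, by dividing each of its sides into $k$ parts. Some box contains a positive mass of lines with non-atomic directions meeting $B(x,R)$. Two of them, $a$ and $a'$, cross in $B(x,R)$. Put $d=(\hat a-\hat a')/\lambda_i$, so that $jd\in G-G$ for $0\le j<k$. Then $G$ has at most $|2G-G|/k=O(R/k)$ classes modulo ${}^*\R\,d$, with a constant independent of $k$.

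Lines whose forms are congruent modulo ${}^*\R\,d$ meet the line $\{d=0\}$ in the same point. So this line, which passes through $a\cap a'$, is cut in at most $(\delta+O(1/k))R$ points. For large $k$ this contradicts Lemma~\ref{lem:zone}.
\end{proof}

\subsection{Valuations}

\begin{lemma}\label{lem:atomic}
For almost every proper $x$, the measure $\nu_x$ is purely atomic.
\end{lemma}
\begin{proof}
Suppose that the non-atomic part $\nu'$ of $\nu_x$ is nonzero. Fix an infinite $R=o(N)$ and put $B=B(x,3R)$. We construct forms that contradict Lemma~\ref{lem:add}.

Let $\phi>0$ be standard and small in terms of $\nu_x$. Choose an internal set $\N$ of lines, given by finitely many intervals of labels, whose direction measure is within $\phi$ of $\nu'$ in total variation. By Lemmas~\ref{lem:hom}--\ref{lem:affine}, the following hold for almost every $y\in B$ and all infinite $r\le10R$.
\begin{itemize}
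\item[(1)] The number of lines of $\N$ meeting $B(y,r)$ is $(2\|\nu'\|+O(\phi))r$, and no pencil contains more than $3\phi r$ of them.
\item[(2)] A function on these lines that takes different values on the two lines of at most $\sqrt\phi\,r^2$ crossings in $B(y,r)$ is constant on $98\%$ of them.
\end{itemize}
By underspill, if the standard number $r_0$ is large, these hold for all $r\in[r_0,10R]$, for all $y$ outside a set of small measure.

Take a grid of points with spacing $r_0/2$, and assign each crossing to a nearest grid point. Let $K$ be a real number field. Let $S$ be a finite set of its places, including the infinite ones, such that $\O_S$ is principal. Call a grid point $y$ \emph{good} if (1) holds for $r=r_0$, and the lines $a$ meeting $B(y,r_0)$ have forms $g_y\sigma_a$, where $g_y\in GL_3({}^*\R)$, $\sigma_a\in\O_S^3$, and all nonzero $3\times3$ minors of the $\sigma_a$ are units.

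Call a good point $y$ \emph{very good} if, for every $r\in[r_0,10R]$, both (1) and (2) hold and all but $\phi r^2$ crossings in $B(y,r)$ are assigned to good points. By Lemma~\ref{lem:rigid} and (T1), we can choose $r_0$, and then $K$ and $S$, so that the crossings not assigned to very good points have arbitrarily small measure. We use the following principle.
\begin{itemize}
\item[$(*)$] Let $F$ be an internal function on lines. Suppose that, for every good $y$, it takes a single value $F(y)$ on all but $10\phi r_0$ of the lines of $\N$ meeting $B(y,r_0)$. Then $F(y)$ is the same for all very good $y\in B$.
\end{itemize}
Indeed, let $y$ be very good. In $B(y,r)$, the function $F$ differs on only $O(\phi r^2)$ crossings of lines of $\N$, so it has a dominant value by (2). By (1), this value is the same for $r$ and $2r$. It equals $F(y)$ for $r=r_0$, and does not depend on $y$ for $r=10R$.

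\smallskip\noindent\emph{The field.}
Choose coordinates so that $g_{y_0}=I$ for one very good $y_0$. Let $F(a)$ indicate whether $a$ is defined over ${}^*K$. At a good point, either four such lines are in general position, and then all lines there are defined over ${}^*K$, or all but one of them are concurrent. So $(*)$ applies, and we may take $g_y\in GL_3({}^*K)$ for every very good $y$.

\smallskip\noindent\emph{The primes outside $S$.}
Let $\mathfrak p$ be any prime of ${}^*\O_S$, standard or not, and extend its absolute value to ${}^*\R$. For nonzero linear functionals $f,f'$ on the space of forms, put $F(a)=|f(a)/f'(a)|_{\mathfrak p}$. At a good point we have $|f(g_y\sigma_a)|_{\mathfrak p}=\|f\circ g_y\|_{\mathfrak p}$ unless the reduction of $\sigma_a$ lies in a certain plane. The minors of the exceptional $\sigma_a$ are non-units, hence zero, so these lines are concurrent.

By $(*)$, the ratio $\|f\circ g_y\|_{\mathfrak p}/\|f'\circ g_y\|_{\mathfrak p}$ is the same for all very good $y$. This holds for all $f,f'$ and $\mathfrak p$. So, once $g_y$ is scaled to have coprime entries, it lies in $GL_3({}^*\O_S)$. Represent each line defined over ${}^*K$ by a primitive vector $\hat a\in{}^*\O_S^3$. At very good points we get
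\[g_y\sigma_a=\lambda_a(y)\,\hat a,\qquad \lambda_a(y)\in{}^*\O_S^\times.\]

\noindent\emph{The places in $S$.}
For $v\in S$, extend $v$ to an embedding of ${}^*\R$ in ${}^*\C$ or ${}^*\C_p$. Choose an affine chart of the dual plane over that field. Normalize it so that the unit ball contains $90\%$ of the lines of $\N$ meeting $B$, but no ball of radius $1/2$ does. This defines a norm $\|\cdot\|_v$ on forms. A \emph{monad} is a class of infinitely close points of the dual plane. No monad has full $\nu'$-mass.

By Lemma~\ref{lem:rigid}, almost every vicinity consists of lines $g\sigma$ with algebraic $\sigma$. Let $s_1\ge s_2\ge s_3$ be the singular values of $g$ at $v$. Standard points that are infinitely close to one line are collinear. So there are two cases.
\begin{itemize}
\item If $s_2=o(s_1)$, all lines of the vicinity outside one pencil lie in a single monad.
\item Otherwise, the lines of the vicinity in any one monad are concurrent, and $\|g\sigma\|_v/s_1$ is non-infinitesimal for all but at most one line.
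\end{itemize}
Since (1) holds for every $\phi$, pencils have density zero among the lines with non-atomic directions in a vicinity. So, for each monad, almost every crossing of two such lines has both or neither of them in that monad. If the first case had positive measure, some monad would have positive $\nu'$-mass, and hence full $\nu'$-mass by Lemma~\ref{lem:conn}. So the second case holds almost everywhere, and by (T2) the exceptional line is almost never present.

Fix $v_0\in S$. By the unit theorem, we may multiply each $\hat a$ by a unit so that $\log\|\hat a\|_v=O(1)$ for all $v\in S\setminus\{v_0\}$. For almost every very good $y$, the unit $\lambda_a(y)/\lambda_b(y)$ then has $\log|\lambda_a(y)/\lambda_b(y)|_v=O(1)$ at these places. By the product formula the same holds at $v_0$, so this unit is standard. Hence almost every vertex near a very good point is tame, which contradicts Lemma~\ref{lem:add}.
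\end{proof}

\subsection{Conclusion}

Suppose first that $\nu_x$ has three atoms. Then the vertices of almost every such vicinity have multiplicity at most three, and hence exactly three by (S3). So its lines form an infinite triangular grid. By Chasles's theorem, as in \cite[Section 4]{GT}, they lie on a unique cubic. If this cubic consists of three concurrent dual lines, the grid consists of three families of equally spaced parallel lines, and $x$ is flat. Otherwise $x$ is curved.

Now suppose that $\nu_x$ has at least four atoms. Use the coordinates of Lemma~\ref{lem:affine} in $B(x,N)$, and rescale a typical vicinity by the diameter of one face. Its faces have non-infinitesimal angles, so its standard part is non-degenerate. It is therefore the image of its algebraic model under a projective map with an invertible standard part.

Lines belonging to the same atom have parallel standard parts. So they are concurrent in the model, and the points of concurrence are collinear. This gives the horizon and property (i). Properties (ii) and (iii) follow by applying (T2) and (T1) to the countably many atoms. \qed

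\section{Proof of Proposition \ref{prop:flat}}\label{sec:flat}

\subsection{Rational lines}

Fix a typical flat crossing $y$, with horizon $L$, and use its affine chart. In this section the \emph{slope} of a line refers to that chart, and $\infty$ counts as algebraic. Distances between parallel lines are measured by their intercepts. The \emph{gap} of a line is its distance to the nearest parallel line of $\A$.

Given $\lambda>0$, a line is \emph{$\lambda$-rational} if its slope is algebraic and, for each standard $k$, its distances to the $k$th parallel line on either side are algebraic multiples of $\lambda$. We will use the following observation in balls around $y$.
\begin{itemize}
\item[(R)] In almost every vicinity whose slopes are all algebraic, all lines are $\lambda$-rational, where $\lambda$ is the gap of any one of them.
\end{itemize}
Indeed, the slopes determine the shapes of all the triangles, so they determine the vicinity up to translation and scaling. By (T2), the successive parallels of each line belong to the vicinity.

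\begin{lemma}\label{lem:slope}
Let $R=o(n)$ be infinite, $K$ standard, and $\lambda>0$. There is a finite set $\Phi$ of algebraic slopes with the following property. Suppose that segments on distinct sides of a convex arc in $B(y,KR)$ are crossed by at least $R/10$ lines, almost all of them $\lambda$-rational. Then one of the segments has its slope in $\Phi$.
\end{lemma}
\begin{proof}
There are $o(R)$ segments, and $O(R)$ crossings on them. Choose a finite set $F$ that contains the slopes of all but $R/1000$ of the $\lambda$-rational lines meeting the ball. Let $b\le R/400$ count the crossings with lines that are not $\lambda$-rational with slope in $F$. The remaining lines have only $o(R)$ crossings on $L$, by Lemma~\ref{lem:typ}(b), and we ignore these.

Let $m$ count the vertices on the segments that lie on two of the remaining lines. By (S1), the segments have at most $m+b+o(R)$ double points. Hence
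\[R/10-b\le|F|m+b+(m+b)+o(R).\]
So $m\ge cR$, for a standard $c>0$ that does not depend on the segments.

It follows that there are $c'R$ disjoint pairs of these vertices, each pair on one segment and separated by at most $k$ crossings, such that the same two slopes from $F$ occur at both vertices of a pair. Here $c'>0$ and $k$ are again standard and independent of the segments. For all but $c'R/10$ of the $\lambda$-rational lines, the distances to the next $k+1$ parallels on each side lie in a fixed finite set of algebraic multiples of $\lambda$. So the vector between the vertices of some pair lies in a fixed finite set of algebraic multiples of $\lambda$.
\end{proof}

Let $I(y)$ be the set of $R=o(n)$ such that all lines meeting $B(y,R)$ have algebraic slopes. For each such $R$ there are only finitely many slopes, by saturation.

\begin{lemma}\label{lem:double}
(a) If $R$ is homogeneous at $y$ and almost every line meeting $B(y,4R)$ has an algebraic slope, then $2R\in I(y)$.\\
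(b) The set $I(y)$ is closed under doubling.
\end{lemma}
\begin{proof}
(a) By (R) and Lemma~\ref{lem:conn}, there is a $\lambda$ such that almost every line meeting $B(y,3R)$ is $\lambda$-rational. Apply Lemma~\ref{lem:slope} to a segment of each line that meets $B(y,2R)$.

For later use, fix an enumeration of the algebraic numbers. Let $D_T(\lambda)$ be the internal set of lines whose gap is $\lambda$ times one of the first $T$ of them. The argument above also shows that, for some standard $T$,
\begin{equation}\label{eq:link}
\text{every line meeting $B(y,R)$ crosses at least $R/10$ lines of $D_T(\lambda)$ in $B(y,3R/2)$.}
\end{equation}

(b) Let $R_0\in I(y)$ be infinite. For every small infinite $k$ there is a homogeneous $R\in[R_0/k,R_0/4]$, and so \eqref{eq:link} holds for this $R$, some $\lambda$, and $T=k$. By underspill, this is true for some standard $k$. It now suffices to show, for this $R$ and every standard $K$, that the faces in $B(y,KR)$ are separated only by lines with algebraic slopes.

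Take $\Phi$ from Lemma~\ref{lem:slope} for the ball $B(y,4KR)$. Let $F$ be a finite set of algebraic slopes containing $\Phi$ and the slopes of all lines meeting $B(y,3R)$. The lines with slopes outside $F$ form a subarrangement. Let $\Omega$ be its face that contains $y$.

Choose a standard $\epsilon>0$ much smaller than $1/|F|$. Increase $T$ so that $D=D_T(\lambda)$ contains all but $\epsilon R$ of the $\lambda$-rational lines meeting $B(y,4KR)$. Call a line with slope in $F$ \emph{weak} if it crosses fewer than $\epsilon R$ lines of $D$ inside $\Omega$ and $B(y,4KR)$. Cut $\Omega$ along all weak lines, and let $\Omega'$ be the piece that contains $y$. By \eqref{eq:link}, no weak line meets $B(y,R)$.

Almost every line that enters $\Omega'$ is $\lambda$-rational. Indeed, it crosses $\epsilon R$ lines of $D$ inside $\Omega$. Since $\partial\Omega$ has only $O(R)$ vertices in the ball, almost every such crossing has its whole vicinity in $\Omega$, and (R) applies.

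Suppose that $\Omega'$ does not contain all faces in $B(y,KR)$. Lemma~\ref{lem:arc} gives an arc of $\partial\Omega'$ through which $R/3-o(R)$ lines enter. The arc has $o(R)$ corners, and these account for $o(R)$ of the lines. By convexity at most $2|F|$ of its sides are weak, and each of these accounts for at most $2\epsilon R+o(R)$ lines. The other sides have slopes outside $F$, and they are crossed by at least $R/10$ lines. This contradicts Lemma~\ref{lem:slope}.
\end{proof}

\subsection{Passing to all scales}

The set $I(y)$ is a countable union of internal initial segments. If it contains every $R=o(n)$, then by saturation one of these segments contains $cn$ for a standard $c>0$. This is the conclusion of Proposition~\ref{prop:flat}.

Otherwise, $I(y)$ has the following overspill property. Countably many internal statements, each true for all large $R\in I(y)$, are all true on some interval $[R_1,R_2]$ beyond $I(y)$, with $R_2/R_1$ infinite and $R_2=o(n)$. By Lemma~\ref{lem:hom}(a), this interval contains a homogeneous scale. Together with Lemma~\ref{lem:double}(a), this shows that if $I(y)$ does not contain every $R=o(n)$, then the following statement is false.
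\begin{itemize}
\item[(U)] For every standard $\epsilon>0$ there is a finite set of algebraic slopes that, for all large $r\in I(y)$, contains the slopes of all but $\epsilon r$ of the lines meeting $B(y,r)$.
\end{itemize}
In particular, by property (iii), the set $I(y)$ always contains infinite numbers.

Suppose now that $x$ is a typical flat crossing, with horizon $L$, and that $I(x)$ does not contain every $R=o(n)$. For infinite $R\in I(x)$, the lines meeting $B(x,R)$ lie in finitely many pencils with vertices on $L$. By Proposition~\ref{prop:local}, almost every crossing in this ball is then flat with horizon $L$. The horizon agrees almost everywhere with an internal function of the crossing. So overspill gives a homogeneous $R\notin I(x)$ such that, in every standard multiple of $B(x,R)$, almost every crossing is flat with horizon $L$ and only $o(R)$ slopes occur. By Lemma~\ref{lem:zone}, the line $L$ misses these balls.

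Represent each line by the affine function that vanishes on it and equals $1$ on a nearest parallel. By (i) and (ii), almost every vertex is tame. By Lemma~\ref{lem:add}, the measure $\nu$ at scale $R$ is purely atomic. Let $w_1,w_2,\dots$ be its atoms, and let $E_i$ be the set of lines with direction $w_i$.

Choose $y$ typical for the measure in $B(x,R)$. Then $R\notin I(y)$. Otherwise Lemma~\ref{lem:double}(b) would make all slopes in $B(x,R)$ algebraic in the chart of $y$. Since three of them occur in the vicinity of $x$, they would be algebraic in the chart of $x$ as well. We finish by proving (U) for $y$, which gives a contradiction.

\paragraph{The case of at least four atoms.}
Use the coordinates of Lemma~\ref{lem:affine}. In them $L$ is infinitely far away, so we may take it to be the line at infinity. The lines of $E_i$ then have true direction infinitely close to $w_i$. The vicinity of $y$ has three lines whose directions are not infinitely close. So the change from the chart of $y$ to these coordinates has, up to scale, a linear part with an invertible standard part. Hence at most one algebraic slope occurs in each $E_i$. By (T1), for large standard $k$ the lines outside $E_1\cup\dots\cup E_k$ have small density in all balls around $y$. This proves (U).

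\paragraph{The case of three atoms.}
Make the $E_i$ internal by changing null sets. Almost every vicinity in $B(x,R)$ is a flat triangular grid with one family in each $E_i$. In such a grid, the slopes and gaps of two families, together with the cyclic order of the three directions, determine the slope and gap of the third.

Let $Y$ be the set of lines that differ in slope or gap from the lines of their own class in the vicinity of $y$. In balls around $y$, almost every vertex on a line of $Y$ lies on a second line of $Y$. We claim that $Y$ is null in $B(y,r)$ for all infinite $r\in I(y)$, which gives (U).

If not, then $Y$ has at least $r/100$ lines meeting $B(y,r)$ for some dyadic $r\in I(y)$. Take the least such $r$, which is infinite. Then $Y$ is null in $B(y,r/4)$, since a typical line of $Y$ meeting that ball would cross about $r/16$ or more lines of $Y$ in $B(y,r/2)$.

Consider the lines of $Y$ meeting $B(y,10r)$. They have finitely many slopes. For each slope and each side of $y$, choose a typical one with at most $\epsilon r$ others between it and $y$; choose none if there are at most $\epsilon r$ in all. The chosen lines bound a face around $y$. It is entered in this ball by only $O(\epsilon r)$ lines of $Y$, so for small $\epsilon$ it does not contain $B(y,2r)$. By Lemma~\ref{lem:arc}, its boundary has an arc crossed by at least $r/20$ lines. Almost every vertex of this arc lies on an entering line of $Y$. For small $\epsilon$ this is a contradiction. \qed

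\section{Proof of Proposition \ref{prop:curved}}\label{sec:curved}

\subsection{Progressions on a cubic}

The group $\operatorname{Pic}^0(\Gamma)$ acts on each component of $\Gamma$, simply transitively on the smooth points of $\Gamma$ in that component. Any two line sections are linearly equivalent. Only $O(1)$ dual lines meet $\Gamma$ in a single point over ${}^*\C$; they are flex tangents or tangents at singular points. Let $Z=Z(\Gamma)$ consist of their pairwise intersections and the singular points of $\Gamma$.

A point of the original plane is \emph{critical} if its pencil does not meet $\Gamma$ in three distinct points. A line outside $Z$ contains at most six critical points. A line $a\in\A\cap\Gamma$ is \emph{regular} if it has two neighbors $a^\pm$ in $\A$ along a smooth real arc of $\Gamma$, and $a^+-a=a-a^-$.

\begin{lemma}\label{lem:reg}
Let $v$ be a vertex. Suppose that all vertices within graph distance two of $v$ are non-critical and lie only on lines of $\Gamma$, and that no edge at $v$ contains a critical point. Then the lines through $v$ are regular.
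\end{lemma}
\begin{proof}
By (S3), the vertex $v$ and its neighbors are triple. So the star of $v=a\cap b\cap c$ is a hexagon, with sides $a^+,b^-,c^+,a^-,b^+,c^-$ in cyclic order. Its corners are $a\cap b^\pm\cap c^\mp$, $a^\pm\cap b\cap c^\mp$ and $a^\pm\cap b^\mp\cap c$.

Slide a point from $v$ along $b$ to the next vertex. The other two lines of $\Gamma$ through it move monotonically along smooth arcs, and pass no line of $\A$ on the way. So $a$ has one neighbor on $\Gamma$ in $\{a^+,c^-\}$ and one in $\{a^-,c^+\}$. Sliding along $c$ gives the pairs $\{a^+,b^-\}$ and $\{a^-,b^+\}$ instead. So the neighbors of $a$ are $a^\pm$. The corners then give $a^+-a=c-c^-=b^+-b=a-a^-$.
\end{proof}

\begin{lemma}\label{lem:special}
Let $\ell\in\A\setminus\Gamma$. If a segment of $\ell$ is crossed by infinitely many lines, all of them regular, then $\ell\in Z$.
\end{lemma}
\begin{proof}
Shorten the segment so that it has no critical point, keeping an infinite number $k$ of crossings. The crossing lines lie on three arcs of $\Gamma$, and on each arc they form an arithmetic progression.

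Let $\mathcal C\subset\Gamma^3$ be the curve of ordered triples of lines that meet at a point of $\ell$. By (S1), a positive proportion of the $k$ crossings are at vertices that lie on two lines from two fixed arcs. We may assume that these vertices give points of one irreducible component $\mathcal C_0$. Between consecutive such vertices, some fixed pair of standard index differences occurs infinitely often. So $\mathcal C_0$ meets one of its translates in infinitely many points. It is therefore invariant under a translation $(\tau_1,\tau_2,\tau_3)$ with $\tau_1$ of infinite order. Each coordinate is a finite-to-one map on $\mathcal C_0$, since $\ell\notin\Gamma$. So all three $\tau_i$ have infinite order.

The translation acts on the normalization of $\mathcal C_0$. At a periodic point, all three coordinates are singular points of $\Gamma$. The points where some coordinate is singular, or is ramified, form a finite invariant set, and so they are periodic.

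Suppose that a dual line through $\ell$ meets $\Gamma$ in exactly two distinct points, and take a point of $\mathcal C_0$ above it. If one of the two is singular then both are, so the dual line is a component of $\Gamma$, which is impossible. Otherwise it is a simple tangent. Then the coordinate given by its transversal intersection is ramified at a smooth point, which is also impossible.

So every dual line through $\ell$ meets $\Gamma$ in one point or in three. If at most one of them met $\Gamma$ in a single point, then the projection from $\ell$ would be an unramified cover of the affine line. It would be trivial, and $\Gamma$ would consist of three concurrent lines. Hence $\ell\in Z$.
\end{proof}

\subsection{Extending the grid}

We prove (a). Let $x$ be typical and curved, and put $\Gamma=\Gamma(x)$. By overspill, it suffices to show that all lines meeting $B(x,R)$ lie in $\Gamma\cup Z$ for every $R=o(n)$. Otherwise there is an infinite $R=o(n)$ such that this holds for $2R$ and fails for $4R$. The lines outside $\Gamma\cup Z$ form a subarrangement. Let $\Omega$ be its face that contains $x$.

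By Lemma~\ref{lem:typ}(b), we can choose an infinite $T=o(R)$ such that every convex arc in $B(x,20R)$ has $o(R/T)$ sides. Cut $\Omega$ along all lines that have fewer than $T$ crossings inside $\Omega$ and $B(x,20R)$. Let $\Omega'$ be the piece that contains $x$. It contains all faces in $B(x,R)$, but not all faces in $B(x,5R)$. Lemma~\ref{lem:arc} gives an arc of $\partial\Omega'$ through which at least $R/3$ lines enter. The corners and the new sides account for $o(R)$ of these lines.

The vertices inside $\Omega$ have multiplicity $O(1)$, apart from the vertices of at most three pencils contained in $\Gamma$. In $B(x,20R)$, those exceptions lie on only $o(R)$ lines. In this ball there are $O(R)$ vertices on $\partial\Omega$, $O(R)$ vertices on lines of $Z$, and $O(R)$ edges that contain a critical point. So only $O(R)$ vertices inside $\Omega$ and the ball fail the hypothesis of Lemma~\ref{lem:reg}.

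Each entering line has at least $T$ crossings there. Hence all but $o(R)$ of the entering lines are regular. Since the arc has $o(R)$ sides, some side lying on $\partial\Omega$ has a segment crossed by infinitely many lines, all of them regular. By Lemma~\ref{lem:special} this side belongs to $Z$, a contradiction.

For (b), almost every line has a positive measure of proper crossings with the nonlinear component of $\Gamma$. By (T2), almost every proper crossing satisfies the hypothesis of Lemma~\ref{lem:reg}. So almost every line is regular. A line $\ell\in\A\setminus\Gamma$ crosses all the others, with at most three lines of $\Gamma$ at each vertex. So it has a segment crossed by infinitely many lines, all of them regular, and $\ell\in Z$ by Lemma~\ref{lem:special}. \qed

\end{document}
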